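# WHITNEY DIFFERENTIABILITY OF THE INVARIANT DENSITY FOR COLLET–ECKMANN MAPS IN HIGHER DIMENSION

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f_a$ be a real analytic family of maps with critical points, and $\rho_a$ the absolutely continuous invariant measure of $f_a$ when it exists. Jiang and Ruelle proposed that $a\mapsto\rho_a$ should be differentiable in the sense of Whitney on a suitable set of Collet–Eckmann parameters, the derivative being the value at $\lambda=1$ of
$$\Psi(\lambda)=\sum_{n=0}^\infty\lambda^n\int\rho_a(dx)\,X(x)\cdot\nabla(A\circ f_a^n)(x).$$
We prove this for critical coverings of the $d$-torus, of large degree, on a nowhere dense set of parameters of nearly full measure. The result holds for a generic critical point if $d\ge6$. It holds for a cubic critical point if $d\ge4$, although sinks then accumulate at every good parameter. In the cubic case the order of differentiability tends to $d/3$ as the degree grows, and this is sharp. For Collet–Eckmann rational maps of the sphere the same method gives every Hölder exponent below $1$.

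&nbsp;

The program of [Ru1] and [JR] has two steps: to understand $\Psi$ under the Collet–Eckmann condition, and to differentiate $f\mapsto\rho_f$ by means of Whitney's theorem [Wh]. For unimodal maps, differentiability has been proved along topological classes [Ru2], [BS], where there are no bifurcations. Across these classes, [BBS] gives Hölder exponents below $1/2$, and increments of order $|t|^{1/2}$ along sequences converging to Markovian maps. Linear response without structural stability is known for some partially hyperbolic maps [Do] and maps with cusps [BG], where no sinks have to be avoided. Ruelle [Ru3] has argued heuristically that it should be restored when the invariant measure has enough dimensions.

Here we carry out both steps in higher dimension, for maps with an isolated critical point. To our knowledge this gives the first chaotic families with linear response on a set of positive measure which is accumulated everywhere by sinks. The mechanism is as follows. A perturbation of size $\delta^3$ only destroys the orbits that pass within $\delta$ of a cubic critical point, and these have mass about $\delta^d$. Maps with folds along a hypersurface are not covered.

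**Setup.**

Let ${\bf T}={\bf R}^d/2\pi{\bf Z}^d$, with normalized volume $dx$, and let $r(x)=\min(1,{\rm dist}(x,2\pi{\bf Z}^d))$. Let $g:{\bf R}^d\to{\bf R}^d$ be real analytic, with $g(x)-x$ periodic and $g(0)=0$. We assume that $J=\det Dg$ vanishes at $0$ and is positive elsewhere on ${\bf T}$, and we consider two cases.

*Generic case:* $d\ge3$ and $J\ge r^2/C$. We put $\Delta=d-2$.

*Cubic case:* $g(x)=O(|x|^3)$ and $\|Dg^{-1}\|\le Cr^{-2}$. We put $\Delta=d$.

For a large integer $N$ we study the maps
$$f_a(x)=a+Ng(x)\pmod{2\pi},\qquad a\in{\bf T}.$$

The first case is what happens when a generic path of diffeomorphisms first acquires a critical point. An example of the second is the system of globally coupled circle maps
$$g_i(x)=x_i-{\sin x_i\over 2d-1}\Big(1+2\sum_{k\ne i}\cos x_k\Big).$$
[Here $Dg=(2d-1)^{-1}\sum_v(1-\cos v\cdot x)\,vv^T$, where $v$ runs over the $e_i$ and the $e_i\pm e_k$, $i<k$. Let $x_i$ be the coordinate farthest from $2\pi{\bf Z}$. For each $k\neq i$, one of $x_k$, $x_i+x_k$ is at least half as far. Hence $Dg\ge r^2/C$.] For $d=1$, $N=2$ this is the critical double standard family of [BMR].

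The transfer operator of $f$ is ${\cal L}\phi(y)=\sum_{fx=y}\phi(x)/|\det Df(x)|$. We write $\|\phi\|=\sup|\phi|+{\rm Lip}\,\phi$.

**Theorem 1.**

*There are compact sets $\Omega=\Omega_N\subset{\bf T}$, with measure tending to $1$ as $N\to\infty$, such that the following holds for any $0<\gamma<\Delta/3$ and all sufficiently large $N$.*

*(a) For $a\in\Omega$ the map $f_a$ has a unique invariant probability density $\rho_a$. We have $\rho_a\ge1/2$, all Lyapunov exponents are positive, and*
$$\|{\cal L}_a^n\phi-\rho_a{\textstyle\int}\phi\|_{L^1}\le C2^{-n}\|\phi\|.\tag{1}$$

*(b) $\Omega$ is nowhere dense. Each of its points is a limit of parameters for which $0$ is periodic. In the cubic case these periodic orbits are sinks.*

*(c) The map $a\mapsto\rho_a$ extends from $\Omega$ to a $C^\gamma$ map ${\bf T}\to L^1$.*

*(d) Suppose $\gamma>1$, which is possible if $d\ge6$ in the generic case and if $d\ge4$ in the cubic case. For $a\in\Omega$, $A\in C^1$ and any $C^2$ vector field $X$, the series $\Psi$ has radius of convergence $>1$. For constant $X$, the derivative of $\int A\rho_a\,dx$ in the direction $X$ is $\Psi(1)$.*

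*(e) In the cubic case, let $\gamma_1>d/3$ and $k\ge1$ be given, and take $N$ sufficiently large. If $E\subset\Omega$ has positive measure then, for a residual set of $A\in C^k$, the function $a\mapsto\int A\rho_a\,dx$ on $E$ has no $C^{\gamma_1}$ extension.*

So in the cubic case linear response fails for $d\le2$ and holds for $d\ge4$. We do not decide $d=3$, and we do not claim that $(d-2)/3$ is optimal in the generic case. Nonconstant directions $X$ are discussed after the proof of (d).

Now let ${\cal C}$ be the set of rational maps of a given degree $\ge2$ whose Julia set is the sphere, whose critical points $c$ are simple, and for which each $|(f^n)'(fc)|$ grows exponentially. This set has positive Lebesgue measure [As]. Each $f\in{\cal C}$ has a unique invariant probability density $\rho_f$ [PR].

**Theorem 2.**

*Every Borel subset of ${\cal C}$ of finite measure contains compact sets, with complement of arbitrarily small measure, on which $f\mapsto\rho_f\in L^1$ is Hölder continuous of every exponent $<1$.*

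Both theorems rest on a criterion which we prove first.

**Assumption A.**

Let $f_t$ be a real analytic family of maps of ${\bf T}$ or of the sphere, with $t$ in a neighborhood of a compact set, and let $\Omega_0$ be a Borel subset of that compact set. We extend $f_t(x)$ to complex $(t,x)$, using flat or stereographic charts centered at $x$ and $f_tx$. Suppose given bounded continuous functions $r_t(x)$, $m_t(x)$ which are positive off the critical set, the latter having volume $0$. With $x_i=f_t^ix$, define
$$\eta_n(t,x)=\min_{0\le i<k\le n}r_t(x_i)\,m_t(x_i)\cdots m_t(x_{k-1}).$$
We assume the following, with uniform constants.

*(A1) Let $(t,x)$ be real and $(t',x')$ complex, with $\tau=(|t'-t|+|x'-x|)/r_t(x)\le1/C$. Then $\|Df_{t'}(x')^{-1}\|\le(1+C\tau)/m_t(x)$, and the Jacobians at the two points have ratio $1+O(\tau)$. If $(t',x')$ is real, the values of $r$, and those of $m$, also have ratio $1+O(\tau)$.*

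*(A2) For $t\in\Omega_0$, ${\cal L}_t^n1$ converges exponentially fast in $L^1$ to a limit $\rho_t$.*

*(A3) For $t\in\Omega_0$, the set $\{x:\eta_n(t,x)<\eta\}$ has volume at most $Cn^C\eta^{\gamma_0}$.*

Call a compact set $\Omega\subset\Omega_0$ *regular* if there is $h_0$ such that $\Omega_0$ fills at least half of each ball $B(t,h)$ with $t\in\Omega$, $h\le h_0$, and if all points of $\Omega$ are density points of $\Omega_0$. By the theorems of Lebesgue and Egorov, there are regular sets with $\Omega_0\setminus\Omega$ of arbitrarily small measure.

**Proposition.**

*Under Assumption A, if $\Omega$ is regular and $\gamma<\gamma_0$, then $t\mapsto\rho_t$ extends from $\Omega$ to a $C^\gamma$ map with values in $L^1$.*

**Continuation of inverse branches.**

Suppose $\eta_n(t,x)\ge\eta$, and put $\epsilon=c\eta/n^2$ with $c$ small. We continue the orbit $x_0,\ldots,x_n$ to an orbit $x_i(t')$ of $f_{t'}$, for complex $|t'-t|<\epsilon$, keeping $x_n$ fixed.

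Move $t'$ along a ray from $t$ with unit speed, and let $\tau_i$ be the quantity $\tau$ of (A1) at time $i$. As long as all $\tau_i\le1/(Cn)$, the implicit function theorem applies and gives
$$|\dot x_i|\le{1+1/n\over m_t(x_i)}\,(|\dot x_{i+1}|+C),\qquad\hbox{hence}\qquad|\dot x_i|\le Cn\,r_t(x_i)/\eta .$$
Since $r_t(x_i)\ge\eta/C$, we get $\tau_i\le Cn\epsilon/\eta=Cc/n$. For small $c$ the continuation therefore exists on the whole ball, and is holomorphic there. By (A1), $|\det Df^n|$ changes by a factor between $1/2$ and $2$. So does $\eta_n$ when $t'$ is real.

Define
$$u(t')(y)=\sum{1\over\pm\det Df^n_{t'}(x_0(t'))},$$
where the sum is over those $x\in f_t^{-n}y$ with $\eta_n(t,x)\ge\eta$, and the signs make the terms positive at $t'=t$. Then $|u(t')|\le2{\cal L}_t^n1$. Thus $u$ is a holomorphic $L^1$-valued function of norm at most $2$ on $|t'-t|<\epsilon$.

For real $t'$ the continued points are distinct preimages of $y$, and they satisfy $\eta_n\ge\eta/2$. They include every preimage with $\eta_n\ge2\eta$, because such a preimage can be continued back to $t$. Therefore
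$${\cal L}_{t'}^n1-u(t')={\cal L}_{t'}^n1_W,\qquad\{\eta_n(t',\cdot)<\eta/2\}\subset W\subset\{\eta_n(t',\cdot)<2\eta\}.\tag{2}$$

**Application of Whitney's theorem.**

We may assume that $\gamma$ is not an integer. Choose $\gamma<\gamma'<\gamma_0$. For $t\in\Omega$ and small $h$, take $\eta=h^{\gamma/\gamma'}$ and $n=\lceil C\log(1/h)\rceil$ with $C$ large. Then $h/\epsilon$ is at most a positive power of $h$. Let $P_{t,h}$ be the Taylor polynomial of $u$ at $t$, of a sufficiently large fixed degree $K$. Cauchy's estimates, (2), (A2) and (A3) give
$$\|\rho_{t'}-P_{t,h}(t')\|_{L^1}\le Ch^\gamma\qquad\hbox{for }t'\in\Omega_0\cap B(t,h).\tag{3}$$

We conclude by Campanato's argument [Ca]. If a set $S$ fills half of a ball $B$, and $P$ is a polynomial of degree $\le K$, then
$$\sup_B|P|\le{C\over|S|}\int_S|P|.\tag{4}$$
[By scaling and compactness there is $c>0$ such that $|P|<c\sup_B|P|$ holds on at most a quarter of $B$. The vector valued case follows by duality.]

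By (3) and (4), the derivatives of order $i$ at $t$ of $P_{t,h}-P_{t,h/2}$ are $O(h^{\gamma-i})$. Let $h\to0$ along dyadic values. The derivatives of $P_{t,h}$ of order $i<\gamma$ converge, with error $O(h^{\gamma-i})$. Those of order $i>\gamma$ are $O(h^{\gamma-i})$. We obtain polynomials $P_t$ of degree $<\gamma$, with bounded coefficients, such that
$$\|\rho_{t'}-P_t(t')\|_{L^1}\le C|t'-t|^\gamma\qquad\hbox{for }t\in\Omega,\ t'\in\Omega_0.\tag{5}$$
For nearby $t,t'\in\Omega$, apply (4) to $P_t-P_{t'}$ on $B(t,|t-t'|)$. Its derivatives of order $i$ at $t$ are then $O(|t-t'|^{\gamma-i})$. These are the compatibility conditions under which Whitney's theorem gives a $C^\gamma$ function with Taylor polynomial $P_t$ at each $t\in\Omega$. [See [St], Chapter VI, Theorem 4. The linear extension formula given there applies without change to Banach valued functions.] This proves the Proposition.

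**The critical orbit.**

We turn to Theorem 1. Until (A3) has been verified, constants are independent of $N$, $a$ and $n$, and $N$ is as large as needed. Put $(b,j)=(1,2)$ in the generic case and $(b,j)=(3,2d)$ in the cubic case. Then
$$|g(x)|\le C|x|^b,\qquad C^{-1}r^j\le J\le Cr^j,\qquad\Delta=bd-j .$$

On the complex ball $|z-x|\le r(x)/C$ we have $|\nabla J|\le Cr(x)$ in the generic case, and $\|D^2g\|\le Cr(x)$ in the cubic case. In both cases it follows that $\|Dg(z)^{-1}\|\le Cr(x)^{-2}$ and $J(z)/J(x)=1+O(|z-x|/r(x))$ on this ball. Thus (A1) holds with
$$m(x)=Nr(x)^2/C_0$$
for a large constant $C_0$.

The map $g$ is a homeomorphism. Indeed it has degree $1$ on ${\bf T}$ and $J>0$ away from $0$, so every $y\ne0$ has exactly one preimage. A second preimage of $0$ would be a regular point, and would give some nearby values two preimages.

Let $F_a=a+Ng$ be the lift of $f_a$ to ${\bf R}^d$, and $\Lambda=C_0N$. For $C_0$ large, $F_a$ is $\Lambda$-Lipschitz, and
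$$|F_a^kx-F_a^kz|\le\Lambda^k|x-z|^b\qquad(z\in2\pi{\bf Z}^d,\ k\ge1),\tag{6}$$
$$|F_ax-F_ax'|\ge m(x)\,|x-x'|\qquad(x,x'\in{\bf R}^d).\tag{7}$$
[For (7), pull back the segment $[gx,gx']$ by $g$. This gives a path from $x$ to $x'$ along which $\int r^2ds\le C|gx-gx'|$. If $|x-x'|\le r(x)/2$, then $r\ge r(x)/2$ on an initial arc of length $|x-x'|$. Otherwise the path contains $\lfloor2|x-x'|/r(x)\rfloor$ consecutive arcs of diameter at least $r(x)/2$, and each contributes at least $r(x)^3/C$.]

Write
$$c_n(a)=F_a^n(0),\qquad\pi_n(x)=\prod_{i=0}^{n-1}r(f_a^ix),\qquad\sigma=1/\log N .$$
Say that $a$ is *$n$-good* if $\pi_k(c_1)\ge\sigma^k$ for all $k\le n$. Let $\Omega_0$ be the compact set of parameters which are $n$-good for all $n$. This is our Collet–Eckmann condition. If $a$ is $n$-good then, for $k\le n$,
$$r(c_k)\ge\sigma^k,\qquad M_k:=m(c_1)\cdots m(c_k)\ge(N\sigma^2/C_0)^k\ge N^{k/2}.$$

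By (7), for any $a'\in{\bf R}^d$,
$$|c_{k+1}(a)-c_{k+1}(a')|\ge m(c_k(a))\,|c_k(a)-c_k(a')|-|a-a'|.$$
We also have $D_ac_{n+1}=Df^n(c_1)\sum_{k=0}^nDf^k(c_1)^{-1}$. Since $\sum_{k=1}^nM_k^{-1}\le1/2$, we get for $n$-good $a$ and *arbitrary* $a'$
$$|c_{n+1}(a)-c_{n+1}(a')|\ge\tfrac12M_n|a-a'|,\qquad|\det D_ac_{n+1}|\ge2^{-d}\det Df^n(c_1).\tag{8}$$
This is a form of Tsujii's transversality [Ts].

Part (b) follows for every $a\in\Omega_0$. The map $a'\mapsto c_{n+1}(a')$ differs from $(1+N+\cdots+N^n)a'$ by a bounded amount, so it is onto. Choose $a'$ so that $c_{n+1}(a')$ is a lattice point nearest to $c_{n+1}(a)$. Then $0$ is periodic for $f_{a'}$, so $a'\notin\Omega_0$, and $|a-a'|\le C/M_n$ by (8). In the cubic case $Df_{a'}(0)=0$, so the orbit is a sink.

**Counting returns.**

Fix $0<s<\Delta$. We use bound periods in the manner of Benedicks and Carleson [BC]. For $\delta\in\{1,\frac12,\frac14,\ldots\}$, let $p(\delta)$ be the least $p\ge1$ with $\delta^b(N\sigma^{-2})^p\ge1$.

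To an orbit $x_0,x_1,\ldots$ we attach *free times* $n_q$ and dyadic numbers $\delta_q$ by
$$n_0=0,\qquad\delta_q/2<r(x_{n_q})\le\delta_q,\qquad n_{q+1}=n_q+p(\delta_q).$$
We ignore the null sets where an orbit hits $0$. Let $H_n$ be the set of $x_0$ for which $n$ is a free time.

**Lemma.** *For $a\in\Omega_0$,*
$$\int\pi_n^{-s}\,dx\le C^n,\qquad\sup{\cal L}_a^n(\pi_n^{-s}1_{H_n})\le C^n.\tag{9}$$
*Moreover, the integral of $\pi_n(c_1(a))^{-s}$ over the $(n-1)$-good parameters is at most $C^n$.*

Fix $\kappa>0$ with $\Delta-s-\kappa(d+j+s)>0$, and let $p=p(\delta)$. For large $N$,
$$(\sigma/2)^{p-1}\ge\delta^\kappa,\qquad N^p\delta^{b-\kappa}\ge1.\tag{10}$$
[The first inequality follows from $\delta^b\le N^{1-p}$. The second is clear unless $\delta^b<N^{-p}$, and in that case $\delta^\kappa\le\sigma^{2p}\le N^p\delta^b$.]

If $r(x)\le\delta$ and $1\le k<p$, then (6) gives
$${\rm dist}(f^kx,c_k)\le(C_0\sigma^2)^k\le r(c_k)/2 .$$
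Hence $r(fx)\cdots r(f^kx)\ge(\sigma/2)^k\ge\delta^\kappa$.

Let $n_Q$ be the last free time $<n$. Call $(\delta_0,\ldots,\delta_Q)$ the *pattern* of the orbit; it determines the free times. With $\Pi=\delta_0\cdots\delta_Q$, we have shown that
$$\pi_n\ge2^{-n}\Pi^{1+\kappa},\qquad\det Df^n\ge C^{-n}N^{dn}\Pi^{j(1+\kappa)}.\tag{11}$$
This uses only that $a$ is $(n-1)$-good.

Tile ${\bf R}^d$ by cubes of side $2\pi$ centered at the lattice points. Let $Z$ be the set of points of the central cube with a given pattern, and let ${\cal N}_q$ be the number of cubes met by $F^{n_q}Z$. In each such cube, $F^{n_q}Z$ lies within $C\delta_q$ of the center. By (6), its image under $F^p$, where $p=p(\delta_q)$, lies in a ball of radius $C\Lambda^p\delta_q^b$. Using (10),
$${\cal N}_{q+1}\le C^p\,(N^p\delta_q^{b-\kappa})^d\,{\cal N}_q.\tag{12}$$

Suppose first that $n_{Q+1}=n$. Since $F^n$ is injective, a point of ${\bf T}$ has at most ${\cal N}_{Q+1}$ preimages in $Z$ under $f^n$. Then (11) and (12) give
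$${\cal L}^n1_Z\le C^n\Pi^{\Delta-\kappa(d+j)}.$$
For an arbitrary pattern, $F^{n_Q}Z$ has volume at most $C{\cal N}_Q\delta_Q^d$. Applying (11) at time $n_Q$, and using $\Delta\le d$, we get
$$|Z|\le C^n\Pi^{\Delta-\kappa(d+j)}.\tag{13}$$
Multiply these bounds by $\pi_n^{-s}\le C^n\Pi^{-s(1+\kappa)}$. A fixed positive power of $\Pi$ remains, and its sum over all patterns is at most $C^n$. This proves (9).

For the last assertion take $x_i=c_{i+1}(a)$, and let $Z$ be the set of $(n-1)$-good $a$ in the central cube with a given pattern. Let $q<Q$, so that $\delta_q\ge\sigma^{n_q+1}$. If $a,a'\in Z$ have $x_{n_q}$ in the same cube, with center $z$, then (8) gives
$$|a-a'|\le C\delta_qN^{-n_q/2}\le CN\delta_q^b .$$
Hence $|F_a^pz-F_{a'}^pz|\le2\Lambda^{p-1}|a-a'|\le C\Lambda^p\delta_q^b$. So (12) holds again for $q<Q$, where ${\cal N}_q$ now counts the cubes met by $x_{n_q}(Z)$. By (8), the map $a\mapsto x_{n_Q}$ is injective on $Z$, with Jacobian at least $2^{-d}\det Df^{n_Q}(c_1)$. We obtain (13) and conclude as before. The Lemma is proved.

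The parameters which are $(n-1)$-good but not $n$-good thus have measure at most $(C\sigma^s)^n$. Therefore $|{\bf T}\setminus\Omega_0|\le C\sigma^s$, an analogue of Jakobson's theorem [Ja]. We let $\Omega$ be a regular subset of $\Omega_0$ with $|\Omega_0\setminus\Omega|\le1/N$.

**Properties of ${\cal L}$.**

Let $a\in\Omega_0$. We induce at hyperbolic times [Al], with smooth cutoffs as in [BS], and use an operator renewal equation [Sa].

Let $\xi:{\bf R}\to[0,1]$ be Lipschitz, equal to $0$ below $1/2$ and to $1$ above $1$. Put
$$\bar\chi_0=1,\qquad\bar\chi_n=\prod_{k=1}^n\big(1-\xi(\pi_k/\sigma^k)\big),\qquad\chi_n=\bar\chi_{n-1}-\bar\chi_n,\qquad{\cal R}_n\phi={\cal L}^n(\chi_n\phi).$$
We claim that, with $\theta=C\sigma^s$,
$$\int\bar\chi_n\,dx\le\theta^n,\qquad{\rm Lip}({\cal R}_n\phi)\le\theta^n\|\phi\|.\tag{14}$$
The first bound follows from (9), since $\pi_n\le\sigma^n$ on the support of $\bar\chi_n$.

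On the support $S_n$ of $\chi_n$ we have $\pi_n\ge\sigma^n/2$, and $\pi_k\le\sigma^k$ for $k<n$. Therefore
$$r(x_k)\ge\pi_{n-k}(x_k)\ge\sigma^{n-k}/2\qquad(k<n).$$
Taking $k=n_Q$ gives $p(\delta_Q)\le n-n_Q$, so $S_n\subset H_n$. Since $\pi_n\le\sigma^{n-1}$ on $S_n$, (9) yields
$${\cal L}^n1_{S_n}\le C^n\sigma^{s(n-1)}.$$
Along an inverse branch $y=x_n\mapsto x_0\in S_n$ we have
$$\sum_{k<n}{\|\partial x_k/\partial y\|\over r(x_k)}\le8\sum_{k<n}\Big({C_0\over N\sigma^3}\Big)^{n-k}\le N^{-1/2}.$$
So the $y$-gradients of $\log\det Df^n$ and of the $\log\pi_k$ are $O(N^{-1/2})$. That of $\chi_n\phi$ is $O(nN^{-1/2}\|\phi\|)$. Summing over the branches, and using $N^{-1/2}\le\sigma^s$, we get (14).

Define $\psi_0=\phi$ and $\psi_n=\sum_{l=1}^n{\cal R}_l\psi_{n-l}$. By induction,
$${\cal L}^n\phi=\sum_{l=0}^n{\cal L}^l(\bar\chi_l\psi_{n-l}).\tag{15}$$
Integrating (15) determines $\int\psi_n$, and we find for $n\ge1$
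$$\psi_n=\int\phi+\sum_{l=1}^n{\cal K}_l\psi_{n-l},\qquad{\cal K}_l\psi={\cal R}_l\psi-\int{\cal R}_l\psi-\int\bar\chi_l\psi .$$
By (14), $\|{\cal K}_l\|\le C\theta^l$, so $\sum3^l\|{\cal K}_l\|\le1/4$ for large $N$. With ${\cal K}(z)=\sum z^l{\cal K}_l$,
$$\sum_nz^n\psi_n=(1-{\cal K}(z))^{-1}\Big(\phi+{z\over1-z}\int\phi\Big),$$
and the only singularity in $|z|\le3$ is the pole at $z=1$. Hence
$$\psi_n=\psi\int\phi+O(3^{-n}\|\phi\|),\qquad\psi=(1-{\cal K}(1))^{-1}1.$$
Inserting this in (15) proves (1), and with it (A2), where $\rho_a=\sum_l{\cal L}^l(\bar\chi_l\psi)$.

By density, ${\cal L}^n\phi\to\rho_a\int\phi$ for every $\phi\in L^1$. This gives uniqueness. For $\phi=1$, induction shows $\|\psi_n-1\|\le1/2$, so ${\cal L}^n1\ge1/2$ and $\rho_a\ge1/2$. By (9) and Borel–Cantelli, almost every $x$ has $\pi_n\ge\sigma^n$ for large $n$, and then $\|Df^n(x)^{-1}\|\le N^{-n/2}$. This proves (a).

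It remains to check (A3). On the support of $\bar\chi_l$ we have $\pi_k^{-s}\circ f^l\le\sigma^{sl}\pi_{l+k}^{-s}$. So (15) and (9) give, uniformly in $i$,
$$\int\pi_k^{-s}\circ f^i\,dx\le\tfrac32\sum_l\sigma^{sl}C^{l+k}\le3C^k.\tag{16}$$
If $\eta_n(a,x)<\eta$, then $(N/C_0)^k\pi_k(f^ix)^3<\eta$ for some $i<n$ and $k\ge1$. By Markov's inequality,
$$|\{\eta_n<\eta\}|\le3n\,\eta^{s/3}\sum_{k\ge1}C^k(C_0/N)^{ks/3}\le n\,\eta^{s/3}.\tag{17}$$
Thus Assumption A holds with $\gamma_0=s/3$. Choosing $s>3\gamma$, we obtain (c) from the Proposition.

**Evaluating $\Psi(\lambda)$.**

From now on constants may depend on $N$. We may assume $1<\gamma<2$. Fix $a\in\Omega$.

The conjugate maps $x\mapsto f_a(x-v)+v$ satisfy Assumption A, with functions $r(x-v)$ and $m(x-v)$, and with *all* $v\in{\bf T}$ as good parameters. Their densities are $\rho_a(\cdot-v)$. By the Proposition, $v\mapsto\rho_a(\cdot-v)$ is $C^\gamma$ with values in $L^1$. Hence $Y=-{\rm div}(\rho_aX)$ belongs to $L^1$, has integral $0$, and satisfies
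$$\|Y(\cdot-v)-Y\|_{L^1}\le C|v|^{\gamma-1}.$$
Mollify $Y$ at scale $\epsilon$ and apply (1). This gives
$$\|{\cal L}_a^nY\|_{L^1}\le C\epsilon^{\gamma-1}+C2^{-n}\epsilon^{-d-1},$$
which is exponentially small for $\epsilon=2^{-n/(d+2)}$. After an integration by parts,
$$\Psi(\lambda)=\sum_n\lambda^n\int A\,{\cal L}_a^nY\,dx ,$$
so the radius of convergence exceeds $1$.

Now let $X$ be a constant unit vector, and let $\dot\rho\in L^1$ be the derivative at $a$, in the direction $X$, of the extension in (c). For $a+h\in\Omega_0$, invariance reads ${\cal L}_a\rho_{a+h}=\rho_{a+h}(\cdot+h)$. Therefore
$$(1-{\cal L}_a)(\rho_{a+h}-\rho_a)=\rho_{a+h}-\rho_{a+h}(\cdot+h).$$
Since $a$ is a density point of $\Omega_0$, we may let $h\to0$ with $h/|h|\to X$. Divide by $|h|$ and use (5). In the limit, $\int\dot\rho=0$ and $(1-{\cal L}_a)\dot\rho=Y$ as distributions. Since ${\cal L}_a^n\dot\rho\to0$, we conclude that $\dot\rho=\sum_n{\cal L}_a^nY$. Thus $\int A\dot\rho\,dx=\Psi(1)$, which proves (d).

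[Other directions are reached by adding parameters. Let $\Phi_w$ be a real analytic family of diffeomorphisms of ${\bf T}$ homotopic to the identity, with $w$ in a compact ball. Put $t=(a,w)$ and $f_t=\Phi_w\circ f_a$. With $z=\Phi_w^{-1}0$, this map is analytically conjugate to $a-z+Ng_w$, where $g_w(x)=g(\Phi_w(x+z))$. The maps $g_w$ satisfy the hypotheses on $g$ uniformly. So (1) and (16) hold for $f_t$ on a set of nearly full measure, and Assumption A follows. The argument above then gives the derivative $\Psi(1)$, with $X$ defined by $\partial_tf_t=X\circ f_t$.]

**The exponent $d/3$ is sharp.**

We prove (e). Choose $0<\tau<1$ with
$$\gamma_1-6k\tau>(1+7\tau)d/3,$$
and an integer $K>\gamma_1/\tau$. Take $N$ so large that (17) holds with $s=d-\tau$, that $\Lambda\le N^{1+\tau/2}$, and that $M_n\ge N^{(1-\tau/2)n}$ on $\Omega_0$.

Let $a_0\in E$ be a density point of $E$, and $E_h=E\cap B(a_0,h)$. Suppose that a $C^{\gamma_1}$ extension exists for a nonmeager set of $A\in C^k$. Taylor's formula and the uniform boundedness principle then give, for all $A\in C^k$ and small $h$,
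$$\inf_{\deg P\le K}\ \sup_{a\in E_h}\Big|\int A\rho_a\,dx-P(a)\Big|\le Ch^{\gamma_1}\|A\|_{C^k}.\tag{18}$$

For large $n$ put
$$\eta=N^{-n},\qquad h=N^{-(1+\tau)n},\qquad\zeta=N^{-6\tau n},\qquad\delta^3=N^{-(1+7\tau)n}.$$
Let $T=T_0n$, with an integer $T_0\ge2$ such that $2^{-T_0}\le N^{-\gamma_1}$. Construct $u$ as in (2), at the parameter $a_0$, for $T$ iterates and the threshold $\eta$. Its ball of holomorphy has radius $cN^{-n}/T^2$, so $u$ is within $O(N^{-\gamma_1n})$ of a polynomial of degree $K$ on $B(a_0,h)$.

For $a\in E_h$ let $\nu_a={\cal L}_a^T1-u(a)\ge0$. By (2) and (17),
$$\int\nu_a\,dx\le CnN^{-(d-\tau)n/3}.\tag{19}$$
Consider the points $x$ with $r(f_a^{T-n-1}x)\le\delta$. They have volume at least $\delta^d/C$, because ${\cal L}_a^i1\ge1/2$. They satisfy $\eta_T\le N\delta^3<\eta/2$. By (6), $f_a^T$ maps them into $B(c_{n+1}(a),\zeta)$. So (2) gives
$$\int_{B(c_{n+1}(a),\zeta)}\nu_a\,dx\ge\delta^d/C.\tag{20}$$

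Choose at least $N^{4\tau dn}/C$ points $a_i\in E_h$ with mutual distances at least $N^{-(1+5\tau)n}$. By (8), the points $c_{n+1}(a_i)$ are $4\zeta$-separated in ${\bf R}^d$. They are also $4\zeta$-separated in ${\bf T}$, since their mutual distances are at most $4\Lambda^nh$, which tends to $0$. Take functions $0\le A_i\le1$ with disjoint supports, equal to $1$ on $B(c_{n+1}(a_i),\zeta)$, and with $\|A_i\|_{C^k}\le C\zeta^{-k}$.

By (18), (1) and the approximation of $u$, the function $a\mapsto\int A_i\nu_a\,dx$ differs on $E_h$ from a polynomial of degree $K$ by
$$O(N^{-(\gamma_1-6k\tau)n})=o(\delta^d).$$
Its value at $a_i$ is at least $\delta^d/C$ by (20). By (4), its mean over $E_h$ is then also at least $\delta^d/C$, with a new constant. Summing over $i$ and using (19), we get
$$N^{4\tau dn}\,N^{-(1+7\tau)dn/3}\le CnN^{-(d-\tau)n/3}.$$
This says $N^{(5d-1)\tau n/3}\le Cn$, which is false for large $n$. Theorem 1 is proved.

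**Rational maps.**

Let $f\in{\cal C}$, let $dx$ be normalized spherical area, and $\rho=\rho_f$. We use two published results.

- By [PR], $\rho$ is bounded below by a positive constant, and there is $\vartheta<1$ such that $\|{\cal L}^n(\psi\rho)-\rho\int\psi\rho\|_{L^1}\le C\vartheta^n\|\psi\|$ for Lipschitz $\psi$.
- By [RS], $\rho\in L^p$ for all $p<2$, since the critical points are simple.

For the moment constants may depend on $f$.

Take $r=m=|f'|$, the spherical derivative. It is comparable to the distance to the critical set. Since second derivatives are bounded, (A1) holds uniformly for maps near $f$.

Fix $\gamma_0<1$. Let $V_n$ be the set of critical values of $f^n$; it has at most $Cn$ points. Let $V_n(\eta)$ be its $\eta$-neighborhood. Since ${\cal L}^k1\le C\rho$, Hölder's inequality gives, for all $k$,
$$\int_{V_n(\eta)}{\cal L}^k1\,dx\le Cn\,\eta^{\gamma_0}.\tag{21}$$
Suppose that $x_1,\ldots,x_n$ avoid $V_n(\eta)$, and let $i<k\le n$. The inverse branch sending $x_k$ to $x_i$ is univalent on $B(x_k,\eta)$ and omits all critical points, of which there are at least two. Koebe's theorem gives
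$$\eta/|(f^{k-i})'(x_i)|\le Cr(x_i).$$
Thus $\eta_n\ge\eta/C$, and (A3) follows from (21).

To get (A2) we need some regularity of $\rho$. For $T$ a power of $2$, let
$$\bar\rho_T={1\over T}\sum_{k<T}{\cal L}^k1,\qquad\eta=T^{-2/\gamma_0}.$$
Let $S_T$ be a standard rotation invariant mollifier at scale $\eta^2$. For $k\le2T$, Koebe's distortion theorem gives $|\nabla\log{\cal L}^k1|\le C/\eta$ outside $V_{2T}(\eta)$. Together with (21), this shows that $S_T$ changes $\bar\rho_T$ and $\bar\rho_{2T}$ by $O(1/T)$ in $L^1$.

If $|A|\le1$, the correlations of $S_TA$ at time $k$ are at most $\min(2,CT^C\vartheta^k)$. Its Birkhoff averages of length $T$ or $2T$ therefore have variance $O(T^{-1}\log T)$ with respect to $\rho\,dx$. Since $\rho$ is bounded below, duality shows that $S_T\bar\rho_T$ and $S_T\bar\rho_{2T}$ are within $O(T^{-1/3})$ of $S_T\rho$ in $L^1$. The same is then true of $\bar\rho_T$ and $\bar\rho_{2T}$. Summing over dyadic $T$, and using $S_T\rho\to\rho$, we find
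$$\|S_T\rho-\rho\|_{L^1}\le CT^{-1/3}.$$
The function $\psi=1/S_T\rho$ thus satisfies $\|\psi\|\le CT^C$ and $\|\psi\rho-1\|_{L^1}\le CT^{-1/3}$. Hence
$$\|{\cal L}^n1-\rho\|_{L^1}\le CT^{-1/3}+CT^C\vartheta^n .$$
Taking $\log T$ to be a small multiple of $n$ gives (A2).

Locally, ${\cal C}$ is therefore an increasing union of Borel sets on which the constants in (A2) and (A3) are uniform. The Proposition applies to each of them. We do this for a sequence $\gamma_0\to1$, discarding sets of arbitrarily small total measure. This proves Theorem 2.
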